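\documentclass[english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{babel}
\usepackage{amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dv}{div}

\title[Inverse nodal problem]{Uniqueness and H\"older stability\\ for the inverse nodal problem in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the nodal sets of the Dirichlet eigenfunctions of $-\Delta\phi+q\phi=\lambda\rho\phi$ determine both the density $\rho$ and the potential $q$, up to the two unavoidable constants, in every bounded domain of $\mathbb{R}^n$. Neither the eigenvalues nor the order of the nodal sets need be known. In Lipschitz domains we obtain a H\"older stability estimate from finitely many approximate nodal sets, and we recover the potential by maximizing a concave functional.

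\medskip
\noindent
{\bf Mathematics subject classification:} 35R30, 35P20, 35B05.

\smallskip
\noindent
{\bf Key words:} inverse nodal problem, internal data, H\"older stability, weighted interpolation inequality.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\Omega$ is a bounded connected open subset of $\mathbb{R}^n$, $n\ge1$, and $\Gamma=\partial\Omega$. No regularity of $\Gamma$ is assumed unless it is stated. The norm $\|f\|_{0,1}$ of $C^{0,1}(\overline\Omega)$ is the sum of $\|f\|_\infty$ and the Lipschitz constant of $f$.

For $M\ge1$, define
\begin{align*}
\mathscr{D}_0(M)&=\{(\rho,q);\ \rho\ge 1/M,\ \|\rho\|_{0,1}\le M,\ \|q\|_\infty\le M\},\\
\mathscr{D}_1(M)&=\{(\rho,q)\in\mathscr{D}_0(M);\ \|q\|_{0,1}\le M\},
\end{align*}
all functions being real valued. To a medium $(\rho,q)\in\mathscr{D}_0(M)$ we attach the problem
\begin{equation}\label{ev}
-\Delta\phi+q\phi=\lambda\rho\phi\ \text{ in }\Omega,\qquad \phi\in H_0^1(\Omega).
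\end{equation}
Let $\lambda_1\le\lambda_2\le\cdots$ be its eigenvalues, and let $(\phi_k)$ be any corresponding real orthonormal basis of $L^2(\Omega,\rho\,dx)$. By interior regularity $\phi_k\in H^2_{\rm loc}(\Omega)\cap C^1(\Omega)$. The nodal set of $\phi_k$ is
\[
Z_k=\{x\in\Omega;\ \phi_k(x)=0\}.
\]
Objects attached to a second medium $(\tilde\rho,\tilde q)$ carry a tilde.

The inverse nodal problem asks whether the sets $Z_k$ determine the medium. For a membrane they are the Chladni figures, the curves that stay at rest at resonance. They do not change when $(\rho,q)$ is replaced by $(\alpha\rho,q+\beta\rho)$, with $\alpha>0$ and $\beta\in\mathbb{R}$, so two constants are necessarily lost. A variable tension $\sigma\in C^{1,1}(\overline\Omega)$, $\sigma>0$, is covered as well, because multiplying the eigenfunctions by $\sqrt\sigma$ leads back to an equation of the form \eqref{ev}.

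The problem was introduced by McLaughlin \cite{Mc}. In one dimension, uniqueness, reconstruction and stability are well understood; see \cite{Mc,HM1,Sh,LT}. In higher dimensions, Hald and McLaughlin \cite{HM2} recovered the potential in rectangles whose sides satisfy a Diophantine condition. Lee and McLaughlin \cite{LM} studied the density of a rectangular membrane, and Karpeshina and McLaughlin \cite{KM} the potential in three-dimensional boxes. These works perturb the explicit product eigenfunctions at high energy and use the small cells cut out by their nodal sets. A general domain offers no such description. To our knowledge uniqueness has remained open there, even for $\rho=1$ and smooth data. Our first result settles this question.

\begin{theorem}[uniqueness]\label{T1}
Let $(\rho,q),(\tilde\rho,\tilde q)\in\mathscr{D}_0(M)$, and let $J$ be the set of indices $k$ for which $Z_k$ coincides with one of the sets $\tilde Z_j$. If
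\begin{equation}\label{dens}
\limsup_{K\to\infty}\frac{\#(J\cap[1,K])}{K}=1,
\end{equation}
then $\tilde\rho=\alpha\rho$ and $\tilde q=q+\beta\rho$ for some constants $\alpha>0$ and $\beta\in\mathbb{R}$.
\end{theorem}

In practice only finitely many nodal sets are observed, and only approximately. The next theorem deals with such data. We write $d_H$ for the Hausdorff distance.

\begin{theorem}[stability]\label{T2}
If $\Omega$ is Lipschitz, there are $C=C(\Omega,M)>0$ and $\mu=\mu(\Omega)>0$ with the following property. Let $(\rho,q),(\tilde\rho,\tilde q)\in\mathscr{D}_1(M)$, $K\ge1$ and $\epsilon\ge0$. Suppose that, for some distinct indices $\pi(1),\dots,\pi(K)$,
\[
d_H\big(Z_k\cup\Gamma,\tilde Z_{\pi(k)}\cup\Gamma\big)\le\epsilon,\qquad 1\le k\le K.
\]
Then there are $\alpha>0$ and $\beta\in\mathbb{R}$ such that
\[
\|\tilde\rho-\alpha\rho\|_\infty+\|\tilde q-q-\beta\rho\|_\infty\le C\Big(\epsilon+\frac1K\Big)^\mu .
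\]
\end{theorem}

The method also gives a reconstruction. Take $\rho=1$ and set
\[
\mathscr{Q}(M)=\Big\{p;\ \|p\|_{0,1}\le M,\ \int_\Omega p\,dx=0\Big\}.
\]
Let $\lambda_k^0$ be the Dirichlet eigenvalues of $-\Delta$ in $\Omega$, and let $\Lambda_k(p)$ be the lowest Dirichlet eigenvalue of $-\Delta+p$ in the open set $\Omega\setminus Z_k$. The functional
\[
\Phi_K(p)=\sum_{k=1}^K\exp\big(-K^{-1/n}\lambda_k^0\big)\Lambda_k(p)
\]
depends on the unknown potential only through $Z_1,\dots,Z_K$. It is concave and continuous for the uniform norm, so it attains its maximum on the compact convex set $\mathscr{Q}(M)$.

\begin{theorem}[reconstruction]\label{T3}
Let $\Omega$ be Lipschitz, $\rho=1$ and $q\in\mathscr{Q}(M)$. Every maximizer $q_K$ of $\Phi_K$ on $\mathscr{Q}(M)$ satisfies
\[
\|q_K-q\|_\infty\le C(\Omega,M)\,K^{-\frac{1}{16n(n+2)}} .
\]
\end{theorem}

Two examples in the square $(0,\pi)^2$ show the limits of Theorem \ref{T1}. If $\rho=1$ and $q=q(x_2)$, there are eigenfunctions $\sin(jx_1)y(x_2)$, $j\ge1$, with $y>0$. Their nodal sets do not depend on $q$, so \eqref{dens} cannot be replaced by the condition that $J$ be infinite. Next, the operators $-\partial_1^2-a\partial_2^2$, $a>0$, share an eigenbasis, so unordered nodal sets cannot determine an anisotropic medium. We do not treat ordered data for anisotropic media, or data confined to a subdomain. In particular, we do not recover the explicit formula of \cite{HM2}, which uses only selected pieces of nodal lines. The exponents above are not optimized.

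The form of our interpolation inequality \eqref{int} follows Choulli and Triki \cite{CT}. To recover $V$ from $Vu^2$, where $\Delta u+Vu=0$, they do not try to keep $u$ away from zero. They estimate the difference of two coefficients against the weight $u^2$, and then remove the weight by an interpolation inequality. That inequality rests on a lower bound for the mass of $u$ in small balls and an optimization over the radius.

We show that nodal data also give weighted estimates, with weights $\phi_k^2$. Two new difficulties appear. First, these estimates are useful only as $k\to\infty$, when the lower bound given by the frequency function in \cite{CT} degenerates. We therefore average over $k$, and take the lower bound from the heat kernel. Second, the difference of the coefficients is controlled only up to an unknown constant for each $k$. We compare these constants by a commutator estimate modeled on Bogoliubov's inequality, as used in \cite{MW}. Our starting point, that $\lambda_k$ is the lowest eigenvalue of each nodal domain of $\phi_k$, is classical and also underlies \cite{HM1,HM2}.

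Section 2 contains the weighted interpolation inequalities. In Section 3 we derive the weighted estimates and prove the three theorems. The heat kernel bounds used in Section 2 are proved in Appendix A.

\section{Weighted interpolation inequalities}

Adding $M(M+1)\rho$ to $q$, and $M(M+1)\tilde\rho$ to $\tilde q$, changes neither the eigenfunctions nor the form of our conclusions. After enlarging $M$, we therefore assume from now on that $q,\tilde q\ge1$. Then
\[
\lambda_k\ge 1/M\quad\text{and}\quad\|\nabla\phi_k\|_{L^2}^2\le\lambda_k.
\]
The letters $C,c$ denote positive constants that depend only on $\Omega$ and $M$, unless more is indicated. Integrals without a domain are over $\Omega$, and $d(x)=\operatorname{dist}(x,\Gamma)$.

Consider the probability measures $dm_k=\rho\phi_k^2\,dx$ and, for $t>0$,
\[
w_k=w_k(t)=(4\pi t)^{n/2}e^{-t\lambda_k},\qquad W_t=\sum_kw_k\,\rho\phi_k^2 .
\]
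The following theorem is analogous to the lower bound on small balls of \cite{CT}. It says in particular that $W_t$ is bounded from below outside a boundary layer of width $C\sqrt t$. The proof is in Appendix A.

\begin{theorem}\label{Theat}
For $k\ge1$, $t>0$ and $x\in\Omega$,
\begin{gather}
ck^{2/n}\le\lambda_k\le Ck^{2/n},\qquad \|\phi_k\|_\infty\le C\lambda_k^{n/4},\label{weyl}\\
\big|W_t(x)-\rho(x)^{n/2}\big|\le C\min\big(1,\sqrt t/d(x)\big).\label{heat}
\end{gather}
\end{theorem}

In particular $W_t\le C$. Integrating this bound at time $at/2$ gives, for $s\ge0$ and $a>0$,
\begin{equation}\label{sum}
t^{n/2}\sum_k(t\lambda_k)^se^{-at\lambda_k}\le C(\Omega,M,s,a),\qquad t>0.
\end{equation}

For $f\in L^\infty(\Omega)$, set
\[
v_k(f)=\min_{\xi\in\mathbb{R}}\int(f-\xi)^2\,dm_k,\qquad V_t(f)=\sum_kw_kv_k(f).
\]
Thus $V_t(f)$ measures $f$ against the weights $\phi_k^2$, with one free constant for each $k$. Its square root is a seminorm, and
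\begin{equation}\label{VL2}
V_t(f)\le\int f^2W_t\,dx\le C\|f\|_{L^2}^2 .
\end{equation}

\begin{theorem}\label{Tint}
(1) If $f\in L^\infty(\Omega)$ and $\liminf_{t\to0}V_t(f)=0$, then $f$ is constant.

\noindent
(2) Let $\Omega$ be Lipschitz and $\mu_0=1/(2n+4)$. For $f\in C^{0,1}(\overline\Omega)$ and $0<t\le1$,
\begin{equation}\label{int}
\osc_\Omega f\le C\|f\|_{0,1}^{1-2\mu_0}\big(V_t(f)+t\|f\|_{0,1}^2\big)^{\mu_0}.
\end{equation}
\end{theorem}

The lower bound on $W_t$ does not suffice for this, since each $m_k$ might concentrate near its own level set of $f$. The next lemma excludes that possibility.

\begin{lemma}\label{Lcom}
If $X$ is a Lipschitz vector field with compact support in $\Omega$, $f\in C^{0,1}(\overline\Omega)$ and $t>0$, then
\[
\Big|\int (X\cdot\nabla f)\,W_t\,dx\Big|\le C\|X\|_{0,1}V_t(f)^{1/2}.
\]
\end{lemma}

\begin{proof}
Assume $\|X\|_{0,1}=1$, and let $(\cdot,\cdot)$ be the scalar product of $L^2(\Omega,\rho\,dx)$. Put
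\[
Tu=X\cdot\nabla u+\frac{\dv(\rho X)}{2\rho}u,\qquad b_{jk}=(T\phi_k,\phi_j),\qquad f_{jk}=(f\phi_k,\phi_j).
\]
Then $b_{jk}=-b_{kj}$, $f_{jk}=f_{kj}$ and $v_k(f)=\sum_{j\ne k}f_{jk}^2$. An integration by parts gives
\[
\int X\cdot\nabla f\,dm_k=-2(f\phi_k,T\phi_k)=-2\sum_jf_{jk}b_{jk}.
\]
We multiply by $w_k$ and sum. The double series converges absolutely, because $\|T\phi_k\|_{L^2}\le C\lambda_k^{1/2}$. Hence
\begin{equation}\label{c1}
\int (X\cdot\nabla f)\,W_t\,dx=-2\sum_k\sum_{j>k}(w_k-w_j)f_{jk}b_{jk}.
\end{equation}

To estimate $b_{jk}$ we use Rellich's multiplier. The function $X\cdot\nabla\phi_k$ is in $H^1$ and has compact support. Test the equation of $\phi_j$ with it, do the same with $j$ and $k$ exchanged, and add. With $S=DX+DX^{T}-(\dv X)I$, this gives
\[
\lambda_j(X\cdot\nabla\phi_k,\phi_j)+\lambda_k(X\cdot\nabla\phi_j,\phi_k)
=\int\big(S\nabla\phi_k\cdot\nabla\phi_j+qX\cdot\nabla(\phi_j\phi_k)\big)\,dx .
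\]
Writing $G_k=S\nabla\phi_k+q\phi_kX$, we obtain
\begin{multline}\label{c2}
(\lambda_j-\lambda_k)b_{jk}=\int G_k\cdot\nabla\phi_j\,dx+\int q(X\cdot\nabla\phi_k)\phi_j\,dx\\
+\frac{\lambda_j+\lambda_k}{2}\int\dv(\rho X)\phi_k\phi_j\,dx .
\end{multline}
The functions $\lambda_j^{-1/2}\phi_j$ are orthonormal for the form $\int(\nabla u\cdot\nabla u'+quu')\,dx$. By Bessel's inequality,
\[
\sum_j\lambda_j^{-1}\Big(\int G_k\cdot\nabla\phi_j\,dx\Big)^2\le\|G_k\|_{L^2}^2\le C\lambda_k .
\]
Divide \eqref{c2} by $\lambda_j\ge\lambda_k$, and apply Bessel's inequality in $L^2(\Omega,\rho\,dx)$ to the last two terms. We find
\begin{equation}\label{c3}
\sum_{j>k}(1-\lambda_k/\lambda_j)^2b_{jk}^2\le C .
\end{equation}
Moreover, for $j>k$,
\[
0\le w_k-w_j\le w_k\min\big(1,t(\lambda_j-\lambda_k)\big)\le w_k(1+t\lambda_k)(1-\lambda_k/\lambda_j).
\]
By \eqref{c3}, the modulus of \eqref{c1} is therefore at most $C\sum_kw_k(1+t\lambda_k)v_k(f)^{1/2}$. The Cauchy--Schwarz inequality and \eqref{sum} finish the proof.
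\end{proof}

\begin{proposition}\label{Pgrad}
For $Y\in C_0^\infty(\Omega;\mathbb{R}^n)$, $f\in C^{0,1}(\overline\Omega)$ and $t>0$,
\[
\Big|\int Y\cdot\nabla f\,dx\Big|\le C\|Y\|_{0,1}V_t(f)^{1/2}+C\sqrt t\,\|f\|_{0,1}\int\frac{|Y|}{d}\,dx .
\]
\end{proposition}

\begin{proof}
Apply Lemma \ref{Lcom} to $X=\rho^{-n/2}Y$, and use \eqref{heat} to replace $W_t$ by $\rho^{n/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tint}]
(1) For $g\in C^{0,1}(\overline\Omega)$, \eqref{VL2} gives
\[
V_t(g)^{1/2}\le V_t(f)^{1/2}+C\|f-g\|_{L^2}.
\]
Apply Proposition \ref{Pgrad} to $g$, and let $t\to0$ along a sequence on which $V_t(f)\to0$. Then
\[
\Big|\int g\dv Y\,dx\Big|\le C\|Y\|_{0,1}\|f-g\|_{L^2}.
\]
Letting $g\to f$ in $L^2$ shows that $\nabla f=0$ in the sense of distributions. Since $\Omega$ is connected, $f$ is constant.

(2) We may assume $\|f\|_{0,1}=1$. There are $r_0,L>0$, depending on $\Omega$, such that for $0<r\le r_0$ and $x,y\in\Omega$ one can find a Lipschitz path $\gamma:[0,1]\to\{d\ge2r\}\cap\Omega$ of length at most $L$ with
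\[
|\gamma(0)-x|+|\gamma(1)-y|\le Lr .
\]
Indeed, starting from a point near $\Gamma$, the vertical direction of a Lipschitz chart leaves the boundary at a linear rate and leads to a fixed compact subset of $\Omega$. Any two points of that subset are joined by a path of bounded length in another fixed compact subset.

Let $\psi_r=r^{-n}\psi(\cdot/r)$, where $0\le\psi\in C_0^\infty(B(0,1))$ has integral one, and set
\[
Y(z)=\int_0^1\psi_r(z-\gamma(s))\,\dot\gamma(s)\,ds .
\]
Then $\|Y\|_{0,1}\le Cr^{-n-1}$ and $\int|Y|/d\,dx\le L/r$. Also
\[
\int Y\cdot\nabla f\,dx=\int_{B(0,r)}\psi_r(z)\big(f(\gamma(1)+z)-f(\gamma(0)+z)\big)\,dz ,
\]
which differs from $f(y)-f(x)$ by at most $Cr$. Proposition \ref{Pgrad} yields
\[
\osc_\Omega f\le C\big(r+r^{-n-1}V_t(f)^{1/2}+r^{-1}\sqrt t\,\big).
\]
This also holds for $r>r_0$, since $\osc_\Omega f\le2$. The choice $r=V_t(f)^{\mu_0}+t^{1/4}$ gives \eqref{int}.
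\end{proof}

\section{Proof of the main results}

We first turn nodal data into bounds on $V_t$. The first lemma is a standard form of Picone's inequality.

\begin{lemma}\label{Lpic}
Every $u\in H_0^1(\Omega)\cap C(\Omega)$ that vanishes on $Z_k$ belongs to $H_0^1(\Omega\setminus Z_k)$. Every $u\in H_0^1(\Omega\setminus Z_k)$ satisfies
\begin{equation}\label{pic}
\int\big(|\nabla u|^2+(q-\lambda_k\rho)u^2\big)\,dx\ge\int_{\Omega\setminus Z_k}\phi_k^2\,|\nabla(u/\phi_k)|^2\,dx .
\end{equation}
\end{lemma}

\begin{proof}
For the first claim we may assume $u\ge0$. The functions $u_s=(u-s)_+$ tend to $u$ in $H^1$ as $s\downarrow0$. Choose $0\le\psi_l\in C_0^\infty(\Omega)$ tending to $u_s$ in $H^1$. Then $\min(\psi_l,u_s)$ also tends to $u_s$. It is supported in $\operatorname{supp}\psi_l\cap\{u\ge s\}$, a compact subset of $\Omega\setminus Z_k$.

If $u\in C_0^\infty(\Omega\setminus Z_k)$, testing \eqref{ev} with $u^2/\phi_k$ gives equality in \eqref{pic}. The general case follows by density, first with the right-hand integral restricted to a compact subset of $\Omega\setminus Z_k$.
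\end{proof}

We shall also use the identity
\begin{equation}\label{ims}
\int\big(|\nabla(\chi\phi_k)|^2+(q-\lambda_k\rho)\chi^2\phi_k^2\big)\,dx=\int|\nabla\chi|^2\phi_k^2\,dx,
\qquad \chi\in C^{0,1}(\overline\Omega),
\end{equation}
which comes from testing \eqref{ev} with $\chi^2\phi_k$.

\begin{lemma}\label{Lcomp}
There are $\eta_0\in(0,1]$ and $b\ge M^2$, depending only on $\Omega$ and $M$, with the following property. If $|\phi_k|\le\eta$ on $\tilde Z_j$, where $0\le\eta\le\eta_0$, then $\tilde\lambda_j\le b\lambda_k$ and, for all $\chi\in C^{0,1}(\overline\Omega)$,
\[
\int\big(|\nabla\chi|^2+(\tilde q-q+\lambda_k\rho-\tilde\lambda_j\tilde\rho)\chi^2\big)\phi_k^2\,dx\ge-C\lambda_k\eta^{1/2}\|\chi\|_{0,1}^2 .
\]
\end{lemma}

\begin{proof}
Let $u=\operatorname{sgn}(\phi_k)(|\phi_k|-\eta)_+$ and $z=\phi_k-u$. Both lie in $H_0^1(\Omega)$. We have $|z|\le\eta$ and
\[
\|\nabla z\|_{L^2}^2=\int\nabla\phi_k\cdot\nabla z\,dx=\int(\lambda_k\rho-q)\phi_kz\,dx\le C\lambda_k\eta .
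\]
Put $Q(y)=\int(|\nabla y|^2+(\tilde q-\tilde\lambda_j\tilde\rho)y^2)\,dx$. Since $\chi u$ vanishes on $\tilde Z_j$, Lemma \ref{Lpic} gives $Q(\chi u)\ge0$.

If $\eta_0$ is small, then $\|u\|_{L^2}\ge c$. As $\|u\|_{H^1}^2\le C\lambda_k$, the choice $\chi=1$ gives $\tilde\lambda_j\le b\lambda_k$. It follows that
\[
|Q(\chi\phi_k)-Q(\chi u)|\le C\lambda_k\eta^{1/2}\|\chi\|_{0,1}^2 .
\]
By \eqref{ims}, $Q(\chi\phi_k)$ is the integral in the statement.
\end{proof}

The next lemma is a Cauchy--Schwarz inequality for quadratic forms that are almost nonnegative.

\begin{lemma}\label{Lcs}
Let $J\subset\mathbb{N}$, $t>0$ and $\|f\|_\infty\le C_0$. For $k\in J$, let $\omega_k\ge0$ and $|c_k|\le C_0+\omega_k$ be such that
\begin{equation}\label{B}
B_k(\chi):=\int|\nabla\chi|^2\phi_k^2\,dx+\int(f-c_k)\chi^2\,dm_k\ge-\omega_k\|\chi\|_{0,1}^2
\end{equation}
for all $\chi\in C^{0,1}(\overline\Omega)$. Suppose that
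\[
\sum_{k\in J}w_k\big(B_k(1)+5\omega_k\big)+\sum_{k\notin J}w_k\le\Theta,\qquad\Theta>0 .
\]
Then, for every $g\in C^{0,1}(\overline\Omega)$ and with $C=C(\Omega,M,C_0)$,
\[
V_t(f)\le C(1+\|g\|_{0,1})\Theta^{1/2}+C\|f-g\|_{L^1}.
\]
\end{lemma}

\begin{proof}
By \eqref{VL2} we may assume $\Theta\le1$ and $g\ne0$. Fix $k\in J$, and let a bar denote the mean with respect to $m_k$. The function $\psi=(g-\bar g)/(2\|g\|_{0,1})$ satisfies $\|\psi\|_{0,1}\le1$, $\bar\psi=0$ and $B_k(\psi)\le C+\omega_k$. For $0<s\le1$, inequality \eqref{B} with $\chi=1-s\psi$ gives
\[
2s\int f\psi\,dm_k\le B_k(1)+5\omega_k+Cs^2 .
\]
Consequently,
\begin{align*}
v_k(f)&=\int f(g-\bar g)\,dm_k+\int(f-\bar f)(f-g)\,dm_k\\
&\le\|g\|_{0,1}\Big(\frac{B_k(1)+5\omega_k}{s}+Cs\Big)+2C_0\int|f-g|\,dm_k .
\end{align*}
For $k\notin J$ we use $v_k(f)\le C_0^2$. Multiply by $w_k$, sum, use $W_t\le C$, and take $s=\Theta^{1/2}$.
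\end{proof}

For $J\subset\mathbb{N}$ and $0<t\le1$, set $a=b^{-2}$ and
\[
E(t)=t^{1/3}+\int\min\big(1,\sqrt t/d\big)\,dx+t^{n/2}\sum_{k\notin J}e^{-at\lambda_k}.
\]
By \eqref{weyl} and \eqref{sum},
\[
t^{n/2}\sum_{k>N}e^{-at\lambda_k}\le C\exp(-ctN^{2/n}).
\]
This has two consequences. First,
\begin{equation}\label{E1}
\liminf_{t\to0}E(t)=0\quad\text{if $J$ satisfies \eqref{dens}.}
\end{equation}
To see it, choose $K_l\to\infty$ with $\#(\{1,\dots,K_l\}\setminus J)=o(K_l)$, and take $t=LK_l^{-2/n}$. The first two terms of $E(t)$ tend to zero, and the third is at most $o(1)+Ce^{-cL}$, where $L$ is arbitrary. Second, if $\Omega$ is Lipschitz, the set $\{d<t^{1/4}\}\cap\Omega$ has measure at most $Ct^{1/4}$. Hence, in that case,
\begin{equation}\label{E2}
E(t)\le Ct^{1/4}\quad\text{if $J=\{1,\dots,N\}$ and $N^{-1/n}\le t\le1$.}
\end{equation}

We can now prove the weighted stability estimates.

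\begin{proposition}\label{Pw}
Let $\pi:J\to\mathbb{N}$ be injective and $0\le\omega\le1$. Suppose that for each $k\in J$ there is $\eta_k\in[0,\eta_0]$ with
\begin{equation}\label{hyp}
|\phi_k|\le\eta_k\ \text{on }\tilde Z_{\pi(k)},\qquad
|\tilde\phi_{\pi(k)}|\le\eta_k\ \text{on }Z_k,\qquad
\lambda_k\eta_k^{1/2}\le\omega .
\end{equation}
Put $\kappa=\rho/\tilde\rho$, $f=(\tilde q-q)/\rho$ and $\delta=\|\rho-\tilde\rho\|_\infty$. Then, for $0<t\le1$ and $g\in C^{0,1}(\overline\Omega)$,
\begin{align}
V_t(\kappa)&\le CE(t)^{1/3},\label{w1}\\
V_t(f)&\le C(1+\|g\|_{0,1})\big(E(t)+\omega+\delta/t\big)^{1/2}+C\|f-g\|_{L^1}.\label{w2}
\end{align}
\end{proposition}

\begin{proof}
For $k\in J$ we write $j=\pi(k)$, $s_k=\tilde\lambda_j/\lambda_k$ and
\[
U_k=\tilde q-q+\lambda_k\rho-\tilde\lambda_j\tilde\rho .
\]
Apply Lemma \ref{Lcomp} twice, the second time with the media exchanged and $\chi=1$. We get $1/b\le s_k\le b$ and
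\begin{equation}\label{two}
\int\big(|\nabla\chi|^2+U_k\chi^2\big)\phi_k^2\,dx\ge-C\omega\|\chi\|_{0,1}^2,\qquad
\int U_k\tilde\phi_j^2\,dx\le C\omega .
\end{equation}
Note that $1/b\le\kappa\le b$ as well.

\smallskip
\textbf{Step 1: the density.} We have $U_k=\tilde q-q-\lambda_k\tilde\rho(s_k-\kappa)$. The choice $\chi=(s_k-\kappa)_+$ in \eqref{two} gives $\lambda_k\int(s_k-\kappa)_+^3\,dm_k\le C$. By H\"older's inequality,
\begin{equation}\label{one}
\int(s_k-\kappa)_+\,dm_k\le C\lambda_k^{-1/3}.
\end{equation}

The negative part of $s_k-\kappa$ is controlled by counting eigenvalues. Let $\tau=t/b$. Since $\pi$ is injective, \eqref{heat} for the second medium gives
\[
(4\pi\tau)^{n/2}\sum_{k\in J}e^{-\tau\lambda_ks_k}\le\int\tilde W_\tau\,dx\le\int\tilde\rho^{\,n/2}\,dx+CE(t).
\]
On the other hand, \eqref{heat} for the first medium, used at the point $x$ and the time $\tau\kappa(x)\le t$, gives
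\[
(4\pi\tau)^{n/2}\sum_{k\ge1}\int e^{-\tau\lambda_k\kappa}\,dm_k
=\int\kappa(x)^{-n/2}W_{\tau\kappa(x)}(x)\,dx\ge\int\tilde\rho^{\,n/2}\,dx-CE(t).
\]
As $\tau\kappa\ge at$, the indices $k\notin J$ contribute at most $CE(t)$ to the last sum. Therefore
\[
t^{n/2}\sum_{k\in J}\int\big(e^{-\tau\lambda_ks_k}-e^{-\tau\lambda_k\kappa}\big)\,dm_k\le CE(t).
\]
By the mean value theorem, the integrand is at least
\[
\tau\lambda_ke^{-t\lambda_k}(\kappa-s_k)_+-\tau\lambda_ke^{-at\lambda_k}(s_k-\kappa)_+ .
\]
Using \eqref{one} and then \eqref{sum}, we obtain
\[
\sum_{k\in J}w_k\,t\lambda_k\int|\kappa-s_k|\,dm_k
\le CE(t)+Ct^{1/3}\,t^{n/2}\sum_k(t\lambda_k)^{2/3}e^{-at\lambda_k}\le CE(t).
\]
Now $v_k(\kappa)\le b\int|\kappa-s_k|\,dm_k$ for $k\in J$, and $v_k(\kappa)\le b^2$ for all $k$. By \eqref{weyl}, at most $C(r/t)^{n/2}$ indices satisfy $t\lambda_k\le r$. Thus, for $0<r\le1$,
\[
V_t(\kappa)\le C\big(r^{n/2}+E(t)/r\big).
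\]
If $E(t)\le1$, we take $r=E(t)^{2/3}$ and get \eqref{w1}. Otherwise \eqref{w1} follows from \eqref{VL2}.

\smallskip
\textbf{Step 2: the potential.} With $c_k=\tilde\lambda_j-\lambda_k$, we have
\[
U_k=\rho(f-c_k)+\tilde\lambda_j(\rho-\tilde\rho)=\tilde\rho(f-c_k)+(f+\lambda_k)(\rho-\tilde\rho).
\]
Let $\omega_k=C_1(\omega+\delta\lambda_k)$, with $C_1=C_1(\Omega,M)$ large enough. The first inequality in \eqref{two} then gives \eqref{B}. Taking $\chi=1$ there, and using the second inequality in \eqref{two}, we find
\begin{equation}\label{ck}
\int f\,d\tilde m_j-\omega_k\le c_k\le\int f\,dm_k+\omega_k .
\end{equation}
In particular $|c_k|\le\|f\|_\infty+\omega_k$. By \eqref{sum},
\[
\sum_{k\in J}w_k\omega_k\le C(\omega+\delta/t)
\]
and
\[
\sum_{k\in J}|w_k-\tilde w_{\pi(k)}|\le Ct^{n/2}\sum_{k\in J}t|c_k|e^{-at\lambda_k}\le C(t+\delta).
\]
Put $f_0=\|f\|_\infty-f\ge0$. By \eqref{ck},
\[
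B_k(1)=\int f\,dm_k-c_k\le\int f_0\,d\tilde m_j-\int f_0\,dm_k+\omega_k .
\]
We sum over $k\in J$. Since $\pi$ is injective and $f_0\ge0$, the terms with a tilde can be completed to a sum over all indices $j$. This gives
\[
\sum_{k\in J}w_kB_k(1)\le\int f_0\,(\tilde W_t-W_t)\,dx+C\big(E(t)+\omega+\delta/t\big).
\]
By \eqref{heat}, the integral is at most $C(E(t)+\delta)$. Lemma \ref{Lcs} therefore applies with $\Theta=C(E(t)+\omega+\delta/t)$, and proves \eqref{w2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
We first check that distinct elements of the basis have distinct nodal sets. Suppose that $Z_k=Z_l$ with $l<k$. For $u=\phi_l$, the left-hand side of \eqref{pic} equals $\lambda_l-\lambda_k\le0$. Hence $\lambda_l=\lambda_k$, and $\phi_l/\phi_k$ is locally constant in $\Omega\setminus Z_k$. So a nontrivial linear combination of $\phi_k$ and $\phi_l$ solves \eqref{ev} and vanishes on a nonempty open set. A solution of $\Delta u+Vu=0$ with bounded $V$ in a connected open set cannot vanish in this way unless it is zero (see \cite{GL}). This contradicts orthogonality.

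For $k\in J$, choose $\pi(k)$ with $Z_k=\tilde Z_{\pi(k)}$. By the preceding paragraph $\pi$ is injective, and \eqref{hyp} holds with $\eta_k=\omega=0$. From \eqref{w1}, \eqref{E1} and Theorem \ref{Tint}(1) we conclude that $\rho/\tilde\rho$ is constant.

Multiplying $\tilde\rho$ by a constant does not change the nodal sets, so we may now assume $\tilde\rho=\rho$. Then $\delta=0$, and \eqref{w2} and \eqref{E1} give
\[
\liminf_{t\to0}V_t(f)\le C\|f-g\|_{L^1}\qquad\text{for all }g\in C^{0,1}(\overline\Omega).
\]
The right-hand side can be made arbitrarily small. By Theorem \ref{Tint}(1), $f=(\tilde q-q)/\rho$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $h=\epsilon+1/K$. We may assume that $h$ is smaller than a constant depending on $\Omega$ and $M$, since otherwise $\alpha=1$ and $\beta=0$ will do.

As $\Omega$ is Lipschitz, there is $\nu=\nu(\Omega)\in(0,1)$ such that every $u\in H_0^1(\Omega)$ with $\Delta u\in L^\infty(\Omega)$ vanishes on $\Gamma$ and satisfies $\|u\|_{C^{0,\nu}(\overline\Omega)}\le C\|\Delta u\|_\infty$; see \cite[Theorems 8.16 and 8.29]{GT}. With \eqref{weyl} this gives
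\[
\|\phi_k\|_{C^{0,\nu}(\overline\Omega)}\le C\lambda_k^{1+n/4}\le Ck^3 .
\]
Let $N$ be the integer part of $h^{-\nu/14}$, so that $N\le K$, and let $J=\{1,\dots,N\}$. For $k\in J$, each point of $\tilde Z_{\pi(k)}$ lies within distance $h$ of $Z_k\cup\Gamma$. Hence $|\phi_k|\le Ck^3h^\nu\le\eta_0$ on $\tilde Z_{\pi(k)}$. Lemma \ref{Lcomp} then gives $\tilde\lambda_{\pi(k)}\le b\lambda_k$, and so in the same way $|\tilde\phi_{\pi(k)}|\le Ck^3h^\nu$ on $Z_k$. Since $\lambda_k\le Ck^2$, condition \eqref{hyp} holds with
\[
\omega=CN^{7/2}h^{\nu/2}\le C/N .
\]

Take $t_1=N^{-1/n}$. By \eqref{w1}, \eqref{E2} and \eqref{int},
\[
\osc_\Omega(\rho/\tilde\rho)\le Ct_1^{\mu_0/12}.
\]
Fix $x_0\in\Omega$ and let $\alpha=\tilde\rho(x_0)/\rho(x_0)$. Then $\|\tilde\rho-\alpha\rho\|_\infty\le Ct_1^{\mu_0/12}$.

Now replace $\tilde\rho$ by $\tilde\rho/\alpha$. The nodal sets do not change, and \eqref{hyp} persists with larger constants. We have $\delta\le Ct_2^2$, where $t_2=t_1^{\mu_0/24}\ge t_1$. By \eqref{E2},
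\[
E(t_2)+\omega+\delta/t_2\le Ct_2^{1/4}.
\]
Since $\|f\|_{0,1}\le C$, we can use \eqref{w2} with $g=f$, and obtain $V_{t_2}(f)\le Ct_2^{1/8}$. A second application of \eqref{int} gives
\[
\osc_\Omega\frac{\tilde q-q}{\rho}\le Ct_2^{\mu_0/8}.
\]
Finally $t_1\le Ch^{\nu/(14n)}$, so both bounds have the form $Ch^\mu$ with $\mu=\mu(\Omega)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $f=q_K-q$, $t=K^{-1/n}$ and $J=\{1,\dots,K\}$. To keep the normalization of Section 2, we add the same constant to $q$ and $q_K$. This affects neither $f$ nor the inequality $\Phi_K(q_K)\ge\Phi_K(q)$.

By Lemma \ref{Lpic}, $\Lambda_k(q)=\lambda_k$. Thus $c_k=\Lambda_k(q_K)-\lambda_k$ satisfies $|c_k|\le\|f\|_\infty$. The function $\chi\phi_k$ belongs to $H_0^1(\Omega\setminus Z_k)$. The variational definition of $\Lambda_k(q_K)$ and \eqref{ims} therefore give \eqref{B} with $\omega_k=0$.

By maximality, $\sum_{k\in J}e^{-t\lambda_k^0}c_k\ge0$. Since $|\lambda_k-\lambda_k^0|\le C$, it follows that $\sum_{k\in J}w_kc_k\ge-Ct$. Using $\int f\,dx=0$, \eqref{heat} and \eqref{E2}, we get
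\[
\sum_{k\in J}w_kB_k(1)+\sum_{k\notin J}w_k\le\int fW_t\,dx+CE(t)\le Ct^{1/4}.
\]
Lemma \ref{Lcs} with $g=f$ gives $V_t(f)\le Ct^{1/8}$. As $f$ has mean zero, \eqref{int} yields
\[
\|f\|_\infty\le\osc_\Omega f\le Ct^{\mu_0/8}=CK^{-\frac1{16n(n+2)}} .\qedhere
\]
\end{proof}

\appendix
\section{}

Estimate \eqref{heat} is a quantitative form of Kac's principle of not feeling the boundary \cite{Ka}. We give a proof because $\Gamma$ is arbitrary and the coefficients have little regularity.

Let $H=\rho^{-1}(-\Delta+q)$ be the self-adjoint operator in $L^2(\Omega,\rho\,dx)$ defined by the form $\int(|\nabla u|^2+qu^2)\,dx$ on $H_0^1(\Omega)$. Since $q\ge0$, this is a Dirichlet form. It satisfies Nash's inequality with a constant depending only on $n$ and $M$. Hence, by \cite[Theorem 2.4.6]{Da}, for all $t>0$,
\begin{equation}\label{nash}
\|e^{-tH}\|_{L^\infty\to L^\infty}\le1,\quad
\|e^{-tH}\|_{L^2\to L^\infty}\le Ct^{-n/4},\quad
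\|e^{-tH}\|_{L^1\to L^\infty}\le Ct^{-n/2}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{Theat}]
\textbf{Step 1.} The bounds on $\lambda_k$ follow from the min-max principle, by comparison with a cube contained in $\Omega$ and a cube containing $\Omega$. The second inequality in \eqref{nash}, with $t=1/\lambda_k$, gives $\|\phi_k\|_\infty\le C\lambda_k^{n/4}$. So the series $\sum_ke^{-t\lambda_k}\phi_k(x)\phi_k(y)$ converges uniformly to the continuous kernel of $e^{-tH}$ with respect to $\rho\,dy$. The third inequality in \eqref{nash} then gives $W_t\le C$. This proves \eqref{heat} when $\sqrt t\ge d(x)$.

\smallskip
\textbf{Step 2.} Fix $x_0\in\Omega$, write $d_0=d(x_0)$ and $\rho_0=\rho(x_0)$, and let $0<t\le d_0^2$. The Gaussian
\[
G(x,s)=\Big(\frac{\rho_0}{4\pi s}\Big)^{n/2}\exp\Big(-\frac{\rho_0|x-x_0|^2}{4s}\Big)
\]
has integral one over $\mathbb{R}^n$ and solves $\rho_0\partial_sG=\Delta G$. Choose $\zeta\in C_0^\infty(B(x_0,d_0))$, equal to $1$ in $B(x_0,d_0/2)$, with
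\[
|\zeta|+d_0|\nabla\zeta|+d_0^2|\Delta\zeta|\le C .
\]
For $u=\zeta G$, the function $F=\partial_su+Hu$ satisfies
\[
\rho F=\zeta(\rho-\rho_0)\partial_sG-2\nabla\zeta\cdot\nabla G-G\Delta\zeta+q\zeta G .
\]
Since $\rho$ is Lipschitz and $d_0\le C$, we have, for $0<s\le d_0^2$,
\[
|F(x,s)|\le Cd_0^{-1}s^{-(n+1)/2}e^{-c|x-x_0|^2/s}.
\]
Thus $\|F(s)\|_{L^1}\le Cd_0^{-1}s^{-1/2}$ and $\|F(s)\|_\infty\le Cd_0^{-1}s^{-(n+1)/2}$. For $0<s<t/2$, Duhamel's formula and \eqref{nash} give
\begin{align*}
\|u(t)-e^{-(t-s)H}u(s)\|_\infty
&\le Ct^{-n/2}\int_0^{t/2}\|F(r)\|_{L^1}\,dr+\int_{t/2}^t\|F(r)\|_\infty\,dr\\
&\le Cd_0^{-1}t^{(1-n)/2}.
\end{align*}
Both functions on the left are continuous in $\Omega$. At $x_0$ the first equals $(4\pi t)^{-n/2}\rho_0^{n/2}$. The second equals
\[
\sum_ke^{-(t-s)\lambda_k}\phi_k(x_0)\int\phi_k\,u(s)\,\rho\,dx ,
\]
which tends to $(4\pi t)^{-n/2}W_t(x_0)$ as $s\to0$, by \eqref{weyl} and dominated convergence. Multiplying by $(4\pi t)^{n/2}$ gives \eqref{heat}.
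\end{proof}

\end{document}
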